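\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Wr}{Wr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\nr}{\mathrm{nr}}

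\title{Analytic Stellarator Equilibria with Nonconstant Pressure\\ and Zero Net Toroidal Current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stellarator is meant to confine a plasma by a rotational transform that comes from geometry alone, with no net toroidal current inside any pressure surface. We prove that the ideal MHD equilibrium equations have exact solutions of this kind. Every embedded real-analytic closed curve in $\R^3$ is the magnetic axis of a real-analytic equilibrium with nested pressure tori, a pressure that decreases outwards, a magnetic well, and zero net toroidal current inside every pressure surface. The rotational transform can be any rational number with denominator at least four, other than the writhe of the curve. In particular, the circle and all knot types occur. We use the closed-field-line construction of de Lacy and Sato, in which the current is an output, and we cancel this current by treating the pressure profile as an additional unknown.
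\end{abstract}

\section{Introduction}

An ideal magnetohydrodynamic (MHD) equilibrium in a compact solid torus $\Omega\subset\R^3$ is a magnetic field $B$ together with a pressure $p$ such that
\begin{equation}\label{eq:mhs}
 \nabla\cdot B=0,\qquad(\nabla\times B)\times B=\nabla p .
\end{equation}
It has \emph{nested pressure surfaces} if the critical set of $p$ is a core curve $\Gamma$, the magnetic axis, and the other level sets are nested tori, the outermost of which is $\partial\Omega$. Both $B$ and $\nabla\times B$ are then tangent to these tori.

Each torus carries two numbers. The \emph{rotational transform} $\iota$ is the number of poloidal turns of a field line per toroidal turn, counted relative to a framing of $\Gamma$ with linking number zero. The \emph{net toroidal current} is the flux of $\nabla\times B$ through a cross-section of the enclosed solid torus, that is,
\begin{equation}\label{eq:I}
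 I=\oint B\cdot dl\qquad\text{along a meridian of the torus.}
\end{equation}

An axisymmetric equilibrium with $\iota\ne0$ must have $I\neq0$. Spitzer's stellarator~\cite{Spitzer} abandons axisymmetry in order to have $\iota\neq0$ with $I=0$, and zero net current on every surface is the standard constraint on its equilibria~\cite{KK,Helander}. Grad~\cite{Grad} doubted that smooth nonsymmetric equilibria exist, with or without this constraint. His conjecture has now been disproved, but the counterexamples leave the original question open.

\begin{problem}[Existence of stellarator equilibria]\label{prob}
Is there a smooth solution of \eqref{eq:mhs} with nested pressure surfaces and nonzero rotational transform such that $I=0$ on every pressure surface?
\end{problem}

\subsection{Statement of the main results}

We write $\Wr(\Gamma)$ for the writhe of a closed curve. For a pressure surface, $\mathsf V$ and $\Psi$ denote the enclosed volume and toroidal flux. A \emph{symmetry} is a Euclidean isometry that preserves $\Omega$ and carries $B$ to $\pm B$.

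\begin{thm}[Existence]\label{thm:main}
Let $\Gamma\subset\R^3$ be an embedded real-analytic closed curve. Let $\iota\neq\Wr(\Gamma)$ be a rational number whose denominator in lowest terms is $q\geq4$. Every neighbourhood of $\Gamma$ contains a solid torus $\Omega$ with analytic boundary that carries a solution $(B,p)$ of \eqref{eq:mhs}, real analytic up to the boundary, with the following properties.
\begin{enumerate}
\item\label{it:1} The field $B$ has no zeros. The pressure surfaces are nested with axis $\Gamma$, and $p$ has a nondegenerate transverse maximum on $\Gamma$.
\item\label{it:2} Each field line other than $\Gamma$ closes after $q$ toroidal turns, and the rotational transform is $\iota$ on every pressure surface.
\item\label{it:3} The net toroidal current is zero on every pressure surface.
\item\label{it:4} There is a magnetic well: $d^2\mathsf V/d\Psi^2<0$ throughout $\Omega$.
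\item\label{it:5} There are only finitely many symmetries, and each of them preserves $\Gamma$.
\end{enumerate}
\end{thm}

This answers Problem~\ref{prob} affirmatively. The curve is prescribed exactly. It may be a circle or a knot of any type, and its curvature may vanish at some points. The plasma can also be surrounded by a vacuum region.

\begin{corollary}\label{cor:vacuum}
Normalise $p=0$ on $\partial\Omega$ and extend $p$ by zero. Then $B$ extends to a Lipschitz solution of \eqref{eq:mhs} on a neighbourhood of $\Omega$ that is curl free outside $\Omega$. In particular, there is no surface current on $\partial\Omega$.
\end{corollary}

The tori we obtain are thin and have no magnetic shear. Their boundary and their pressure profile are produced by the construction. Beyond part~\ref{it:4}, we make no claim about stability.

\subsection{Relation to previous work}

Lortz~\cite{Lortz} constructed mirror-symmetric equilibria with nonconstant pressure and closed field lines, and these have $\iota=0$. The equilibria of Bruno and Laurence~\cite{BL} and of Enciso, Luque and Peralta-Salas~\cite{ELP} have piecewise constant pressure and current sheets.

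Smooth counterexamples to Grad's conjecture appeared in 2026. In those of G\'omez-Serrano, Liehr and Taylor~\cite{GSLT} the field lines are closed poloidal loops, so $I\neq0$ by \eqref{eq:I}. Landreman~\cite{Landreman} found explicit families, one of them with shear, which were extended in~\cite{ICLT,IJLCT}. De Lacy and Sato~\cite{dLS} obtained analytic equilibria with a circular axis, $\iota=2$ and no symmetry; their current density does not vanish on the axis. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} realised every knot type in the $C^\infty$ class by deforming a multiple cover of a current-carrying axisymmetric equilibrium, with an axis selected by the construction. In the other direction, L\'opez~\cite{Lopez} and Sengupta et al.~\cite{Sengupta} found exact vacuum fields with nested flux surfaces and $\iota\ne0$. These have $I=0$ but no pressure gradient. Bhattacharjee et al.~\cite{BSDF} added an anisotropic pressure to such fields, which changes \eqref{eq:mhs}. To our knowledge, Theorem~\ref{thm:main} gives the first smooth solutions of \eqref{eq:mhs} that combine nested pressure surfaces, $\iota\neq0$ and $I\equiv0$.

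Our method starts from~\cite{dLS}, and we take four things from that paper. The unknown is an embedding in labels that are constant along closed field lines, so that integration along the field has no small denominators. The transverse equations are reduced to a planar div--curl system, whose harmonic solutions serve as free data. This system is inverted with the gain of a full derivative in a norm with binomial weights. Finally, a derivative along the axis is paid for by a transverse one. In~\cite{dLS} the last point rests on a linear bound for the frequencies. To admit an arbitrary analytic axis, we replace that bound by the conical domains familiar from the Cauchy--Kovalevskaya theorem~\cite{Walter}.

Several other ingredients are formal ideas from plasma physics. The transform and the well produced by rotating elliptical and triangular cross-sections go back to Mercier~\cite{Mercier}. Averaging over a rapid rotation is the stellarator expansion of Greene and Johnson~\cite{GJ}, and our thin-tube limit is the steady form of Strauss's reduced equations~\cite{Strauss}. The solvability condition on closed lines is Hamada's~\cite{Hamada}. That pressure gradient, current and shear are related locally on each surface is the basis of local equilibrium theory~\cite{HN}. What we add is the use of this relation to solve for the pressure profile, with an inverse that is bounded uniformly in the degree.

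\subsection{Ideas of the proof}

We require all field lines to close, and we label them by a complex variable $z$ in such a way that $p$ is a function of $|z|^2$ (Section~\ref{sec:labels}). Keeping the lines closed generally needs a net current. The condition $I\equiv0$ is therefore one further equation for each power $|z|^{2n}$.

The pressure profile supplies one further unknown for each power. A pressure gradient in a curved tube drives a Pfirsch--Schl\"uter current. If the flux surfaces are displaced from one another, the field of this current changes the rotational transform, and so changes the net current needed to keep the lines closed. We show that adding $|z|^{2n}$ to the pressure adds $D_n|z|^{2n}$ to the mean current density, to leading order, with $|D_n|$ comparable to $n$. This is precisely the growth required for a bounded inverse in the spaces of Section~\ref{sec:norms}.

The transform is produced by a weak, rapidly rotating quadrupole field. We superpose a hexapole field whose beat with the quadrupole displaces the surfaces in resonance with one Fourier mode of the curvature. This single choice gives both the lower bound on $|D_n|$ and the magnetic well. Section~\ref{sec:limit} solves the equations in the limit of an infinitely thin tube. Section~\ref{sec:construction} continues the solution to positive thickness, and Section~\ref{sec:properties} derives its properties. The explicit computations are in Appendix~\ref{app}.

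\section{Field-line labels and the choice of data}\label{sec:labels}

In this section, we rewrite \eqref{eq:mhs} and the condition $I=0$ in field-line labels, and we define the system to be solved.

\subsection{The frame and the labels}

After a dilation, $\Gamma$ has length $2\pi$. Let $s$ be arclength and $t=\Gamma'$, and put
\[
 \gamma=\iota-\Wr(\Gamma)\neq0,\qquad\varrho=e^{2\pi i\iota}.
\]
Choose an analytic positive orthonormal frame $(n_1,n_2,t)$, defined for $s\in\R$, that twists at the constant rate $\gamma$:
\[
 n_1'=\gamma n_2-\kappa_1t,\qquad n_2'=-\gamma n_1-\kappa_2t,\qquad t'=\kappa_1n_1+\kappa_2n_2 .
\]
By the formula $\mathrm{Lk}=\mathrm{Tw}+\Wr$~\cite{Fuller}, this frame makes $\gamma+\Wr(\Gamma)=\iota$ turns per transit relative to a framing with linking number zero. In particular, the frame at $s+2\pi$ is the frame at $s$ rotated by $2\pi\iota$.

We identify planar vectors with complex numbers, so that $\kappa=\kappa_1+i\kappa_2$, $V\cdot V'=\Re(\bar VV')$ and $V\times V'=\Im(\bar VV')$. The label is $z=z_1+iz_2$, and $\partial,\bar\partial$ are the Wirtinger derivatives. The operators $d,\nabla,\dv,\curl$ act on $z$ at fixed $s$, and a $2$-form is identified with its density. For vectors, $dV\wedge dV'$ means $d(V\cdot dV')$. Thus
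\begin{equation}\label{eq:dbar}
 dV\wedge dz=\curl V,\qquad \dv V+i\curl V=2\partial V .
\end{equation}

A \emph{scalar} is a real function $F(z,s)$, and a \emph{vector} is a complex function $V(z,s)$, such that
\begin{equation}\label{eq:twist}
 F(z,s+2\pi)=F(\varrho z,s),\qquad V(z,s+2\pi)=\varrho^{-1}V(\varrho z,s).
\end{equation}
A monomial $z^a\bar z^be^{i\nu s}$ can occur in a scalar only if $\nu\in\Z+(a-b)\iota$, and in a vector only if $\nu\in\Z+(a-b-1)\iota$. Its \emph{degree} is $a+b$. A series has \emph{order} $N$ if it has no terms of degree less than $N$. The curvature is a vector of degree zero:
\[
 \kappa=\sum_{\nu\in\Z-\iota}\kappa_\nu e^{i\nu s}.
\]

All these functions have period $2\pi q$ in $s$. We write $\av F$ for the mean over that period and $\Pi F=F-\av F$, and $\partial_s^{-1}F$ is the primitive of $\Pi F$ with mean zero. A scalar is \emph{radial} if it depends only on $|z|^2$. For an $s$-independent scalar $F$, we write $[F]_\rad$ for the sum of its monomials with $a=b$, and $[F]_\nr=F-[F]_\rad$. Since $q\geq4$,
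\begin{equation}\label{eq:low}
\begin{minipage}{0.86\textwidth}
vectors of degree $0$ have mean zero, $s$-independent scalars have no terms of degree $1$ or $3$, and their terms of degree $2$ are radial.
\end{minipage}
\end{equation}

\subsection{Reduction of force balance and of the current}

For a vector $x$, a scalar $\lambda>0$ and a radial scalar $p$, set
\begin{equation}\label{eq:X}
 X(z,s)=\Gamma(s)+x_1n_1+x_2n_2,\qquad B\circ X=\lambda\,\partial_sX,
\end{equation}
and let $p$ also denote the function on the image whose pullback is $p$. By \eqref{eq:twist}, $X$ is defined on the solid torus obtained from $\{|z|\le\rho\}\times\R$ by identifying $(z,s+2\pi)$ with $(\varrho z,s)$. Put
\[
 h=1-\kappa\cdot x,\qquad\dot x=\partial_sx+i\gamma x,\qquad
 \Lambda=\lambda(h^2+|\dot x|^2),\qquad A=\lambda\,\dot x\cdot dx .
\]

\begin{lemma}\label{lem:reduction}
Suppose that $X$ is an embedding and that
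\begin{equation}\label{eq:reduced}
 \partial_s(\lambda h\det\nabla x)=0,\qquad\partial_sA-d\Lambda=\lambda^{-1}dp .
\end{equation}
Then $(B,p)$ solves \eqref{eq:mhs}, and the net toroidal current of the surface $|z|=\rho$ is $\int_{|z|\le\rho}\av{dA}$.
\end{lemma}

\begin{proof}
The tangential and normal components of $\partial_sX$ are $h$ and $\dot x$. The volume element is therefore $h\det\nabla x\,dz_1\,dz_2\,ds$, and the first equation says that $\nabla\cdot B=0$. The $1$-form dual to $B$ pulls back to $\Lambda\,ds+A$. Force balance says that the contraction of $B$ with the exterior derivative of this form is $dp$. That contraction is $\lambda(\partial_sA-d\Lambda)$, which gives the second equation. By \eqref{eq:I}, the current is $\oint_{|z|=\rho}A$. This integral does not depend on $s$, by the second equation, because $dp$ vanishes along the circle. It thus equals its mean, and Stokes' theorem applies.
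\end{proof}

\subsection{The data and the system}\label{subsec:data}

Choose a frequency $\omega\in\Z-2\iota$ with the same sign as $\gamma$. Its modulus will be large. Put
\[
 r=\sqrt{\gamma/\omega},\qquad c=\sqrt{1+r^2},\qquad E=e^{i\omega s},\qquad MV=cV+rE\bar V .
\]
The real-linear map $M$ is symmetric with determinant one, and it takes vectors to vectors. It maps circles to rotating ellipses. We set
\[
 g=M^2,\qquad\hat\kappa=M\kappa,\qquad k=\partial_s^{-1}\hat\kappa,\qquad\dot M=\partial_sM+i\gamma M .
\]
Direct multiplication gives
\[
 M\dot MV=i(\gamma-\omega r^2)V+i\omega cr E\bar V=i\omega crE\bar V,
\]
so $M\dot M$ is symmetric. For $\xi=MY$ and $\dot\xi=\partial_s\xi+i\gamma\xi$, the form $(M\dot MY)\cdot dY$ is then exact, and hence
\begin{equation}\label{eq:irrot}
 d\dot\xi\wedge d\xi=d(g\,\partial_sY)\wedge dY .
\end{equation}
This identity expresses that the rotating ellipse produces the transform $\iota$ without current on the axis.

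For a function $f(s)$, the field $f\bar\xi^{\,N}$ is free of divergence and curl in the variable $\xi$. Pulling it back by $\xi=Mz$ shows that
\begin{equation}\label{eq:harmonic}
 V=M^{-1}\bigl(f\,(\overline{Mz})^N\bigr)\qquad\text{satisfies}\qquad\dv V=\curl(gV)=0 .
\end{equation}
These are our harmonic data. Since $\Gamma$ is closed, $\kappa\not\equiv0$. Fix $\nu_0$ with $\kappa_{\nu_0}\neq0$, and define the hexapole datum by
\begin{equation}\label{eq:v2}
 b(s)=\kappa_{\nu_0}e^{i\nu_0s},\qquad
 v_2=M^{-1}\Bigl(\frac{b'E}{2r}\,(\overline{Mz})^2\Bigr),\qquad\chi_2=\partial_s^{-1}v_2 .
\end{equation}

For an $s$-independent or $s$-dependent series without terms of degree zero, let $\mathcal N^{-1}$ divide the terms of degree $N$ by $N$. For a $1$-form $V\cdot dz$, put $\mathcal H(V\cdot dz)=\mathcal N^{-1}(z\cdot V)$. By the Poincar\'e lemma, $\mathcal H\,dF=F$ if $F$ has order one, and a closed form annihilated by $\mathcal H$ is zero.

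\begin{mydef}[The system]\label{def:system}
The parameters are a thickness $\varepsilon$, an amplitude $\tau$ and a pressure coefficient $\beta$. The unknowns are a vector $v$ with mean zero, an $s$-independent vector $\phi$, a scalar $\ell$, all of order two, and a radial scalar $P_*$ of order four. Put
\begin{gather*}
 \chi=\partial_s^{-1}v,\qquad Y=z+\phi+\tau\chi,\qquad\xi=MY,\qquad J=\det\nabla Y,\qquad P=\beta|z|^2+P_*,\\
 h=1-\varepsilon\hat\kappa\cdot Y,\qquad
 \mu=\frac1\lambda=\frac{h^2+\varepsilon^2|\dot\xi|^2}{1+\varepsilon\tau\ell},\qquad\alpha=\lambda\,\dot\xi\cdot d\xi .
\end{gather*}
The system is $\E=0$, where
\begin{equation}\label{eq:E}
\begin{aligned}
 \E_1&=\tau^{-1}\partial_s(\lambda hJ),&
 \E_2&=\tau^{-1}\Pi\,d\alpha-\varepsilon^{-1}\partial_s^{-1}(d\mu\wedge dP),\\
 \E_3&=-(2\varepsilon\tau)^{-1}[\av\mu]_\nr,&
 \E_4&=\tau^{-1}[\av{d\alpha}]_\rad,\\
 \E_5&=\ell+\mathcal H(\mu\,dP-\varepsilon\tau^{-1}\partial_s\alpha).
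\end{aligned}
\end{equation}
\end{mydef}

\begin{lemma}\label{lem:system}
If $\varepsilon\tau\neq0$ and an analytic solution of $\E=0$ is given, then $x=\varepsilon\xi$, $\lambda$ and $p=\varepsilon\tau P$ satisfy \eqref{eq:reduced} and $[\av{dA}]_\rad=0$.
\end{lemma}

\begin{proof}
Here $\Lambda=1+\varepsilon\tau\ell$, $A=\varepsilon^2\alpha$ and $\det\nabla x=\varepsilon^2J$. So $\E_1=0$ is the first equation of \eqref{eq:reduced}, and $\E_4=0$ is the last assertion. The second equation of \eqref{eq:reduced} is the vanishing of
\[
 \Phi=d\ell+\mu\,dP-\varepsilon\tau^{-1}\partial_s\alpha .
\]
By $\E_2=0$ we have $d\Phi=\av{d\mu\wedge dP}=d\av\mu\wedge dP$. This is zero, since $\av\mu$ is radial by $\E_3=0$. Finally, $\mathcal H\Phi=\E_5=0$, and so $\Phi=0$.
\end{proof}

\section{Weighted norms and the planar div--curl system}\label{sec:norms}

In this section, we introduce spaces in which \eqref{eq:E} loses no derivatives, and we invert the planar operator that forms its principal part.

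\subsection{Norms}

For $\sigma>0$, let
\[
 w_N(\nu)=\max_{0\le t\le1}t^Ne^{\sigma(1-t)|\nu|}.
\]
For a series $F=\sum F_{ab\nu}z^a\bar z^be^{i\nu s}$ with $\nu\in q^{-1}\Z$, and with $N=a+b$ in each term, define
\[
 \|F\|=\sum|F_{ab\nu}|\binom Na^{-1}w_N(\nu),\qquad
 \|F\|_1=\sum|F_{ab\nu}|\,N\binom Na^{-1}w_{N-1}(\nu).
\]
Let $\A$ be the space of series with $\|F\|<\infty$, and $\A^1$ the space of series of order one with $\|F\|_1<\infty$. Define $\partial^{-1}$ by $\partial^{-1}(z^a\bar z^b)=z^{a+1}\bar z^b/(a+1)$.

\begin{prop}[Basic estimates]\label{prop:norms}
The following hold with constants independent of $\sigma$, except for the factor displayed in (c).
\begin{enumerate}
\item[(a)] $\|FG\|\le\|F\|\|G\|$, and $\|fF\|_1\le\|f\|\|F\|_1$ if $f$ depends only on $s$.
\item[(b)] $\max\{\|F\|,\|\partial F\|,\|\bar\partial F\|\}\le\|F\|_1\le\|\partial F\|+\|\bar\partial F\|$ for $F$ of order one. Hence $\|FG\|_1\le4\|F\|_1\|G\|_1$.
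\item[(c)] $\|\partial_sF\|\le\sigma^{-1}\|F\|_1$.
\item[(d)] $\partial_s^{-1}$, $\Pi$, $\av\cdot$ and $[\,\cdot\,]_\rad$ are bounded on $\A$ and on $\A^1$.
\item[(e)] $\partial^{-1}$ and $\mathcal H$ are bounded from $\A$ to $\A^1$. The operator $\nabla\mathcal N^{-1}$ is bounded on the $s$-independent elements of $\A^1$ of order two.
\item[(f)] Every element of $\A$ is a real-analytic function on $\{|z|<\tfrac12\}\times\R$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to check (a)--(e) on monomials. Part (a) follows from
\[
 w_{N+N'}(\nu+\nu')\le w_N(\nu)w_{N'}(\nu'),\qquad\binom{N+N'}{a+a'}\ge\binom Na\binom{N'}{a'} .
\]
Let $m=z^a\bar z^be^{i\nu s}$. If $a\geq1$, the identity $a\binom{N-1}{a-1}^{-1}=N\binom Na^{-1}$ gives $\|\partial m\|=\|m\|_1$. Likewise $\|\bar\partial m\|=\|m\|_1$ if $b\ge1$. Together with $w_N\le w_{N-1}$ and the Leibniz rule, this proves (b). It also gives $\|\partial^{-1}m\|_1=\|m\|$.

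For $\nu\ne0$, the maximum defining $w_N(\nu)$ is attained at $t=\min\{1,N/(\sigma|\nu|)\}$. Hence $|\nu|w_N(\nu)\le\sigma^{-1}Nw_{N-1}(\nu)$, which is (c). Part (d) holds because nonzero frequencies satisfy $|\nu|\ge1/q$.

For (e), we have $\|\mathcal N^{-1}(\bar zm)\|_1=\binom{N+1}a^{-1}w_N(\nu)\le\|m\|$, and conjugation is an isometry. If $\nu=0$, then $w_N=1$ and $\|\bar\partial\mathcal N^{-1}m\|_1\le\frac{N-1}N\|m\|_1$.

For (f), treat $z,\bar z,s$ as independent complex variables. On the set $|z|+|\bar z|+|\Im s|/\sigma\le1$ we have $|m|\le\|m\|$, as one sees by taking $t=|z|+|\bar z|$. So the series converges uniformly there.
\end{proof}

We use the following real Banach spaces. The unknown $u=(v,\phi,P_*)$ lies in the space $\mathcal U$ of triples in $\A^1$ as in Definition~\ref{def:system}. The target is
\[
 \mathcal T=\mathcal S\times\mathcal S\times\mathcal S_\nr\times\mathcal S_\rad .
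\]
Here $\mathcal S$ consists of the scalars in $\A$ of order one with mean zero, $\mathcal S_\nr$ of the $s$-independent scalars in $\A^1$ without radial part, and $\mathcal S_\rad$ of the radial scalars in $\A$ of order two. By \eqref{eq:low}, the elements of $\mathcal S_\nr$ have order four.

We also use the implicit function theorem in the following standard form. Let a $C^1$ map between Banach spaces, depending on parameters, vanish at a point where its derivative has a bounded right inverse. Then for nearby parameters it has zeros that tend to this point, and its derivative at these zeros has a bounded right inverse. To see this, apply the usual theorem along the range of the right inverse.

\subsection{The div--curl system and the harmonic data}

Choose $\sigma_0$ so that $\kappa\in\A$ for $\sigma=\sigma_0$, and let $\sigma\le\sigma_1:=\min\{\sigma_0,1/|\omega|\}$. Then $\|E\|\le e$. In this subsection and in Proposition~\ref{prop:D}, $O(r)$ denotes a bound $Cr$, where $C$ depends on $\Gamma$, $\iota$ and $\nu_0$ but not on $\omega$ or $\sigma$. For example, $g-\mathrm{Id}$ and $\hat\kappa-\kappa$ are $O(r)$. Note that $r\to0$ as $|\omega|\to\infty$.

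\begin{prop}[Right inverse]\label{prop:R}
For large $|\omega|$ there is a bounded linear map $\RR$ from $\mathcal S\times\mathcal S$ to the vectors in $\A^1$ of order two with mean zero such that $V=\RR(F_1,F_2)$ satisfies
\[
 \dv V=F_1,\qquad\Pi\curl(gV)=F_2 .
\]
It raises the degree by one, and $\RR=\RR_0+O(r)$, where $\RR_0(F_1,F_2)=\frac12\partial^{-1}(F_1+iF_2)$.
\end{prop}

\begin{proof}
The map $\RR_0$ is bounded by Proposition~\ref{prop:norms}(e), and its values are vectors with mean zero. Let $KV=(\dv V,\Pi\curl(gV))$. By \eqref{eq:dbar}, $K\RR_0=\mathrm{Id}+O(r)$ on $\mathcal S\times\mathcal S$, and this operator preserves the degree. Take $\RR=\RR_0(K\RR_0)^{-1}$.
\end{proof}

The next proposition is proved in Appendix~\ref{app}.

\begin{prop}[Harmonic data]\label{prop:data}
For large $|\omega|$ the following hold.
\begin{enumerate}
\item[(a)] The vector $v_2$ has mean zero, and
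\[
 \chi_2=\chi^0+O(r),\qquad\chi^0=b\,z\bar z-\tfrac12\bar b\,z^2,
\]
where the error is measured in the norm $\|\cdot\|$ of the three coefficient functions of $s$.
\item[(b)] $\av{\hat\kappa\cdot\chi_2}=U|z|^2$ with $U=|\kappa_{\nu_0}|^2+O(r)>0$.
\item[(c)] There is a vector $v^\sharp\in\A^1$ of degree three with mean zero such that $\dv v^\sharp=0$ and $\curl(gv^\sharp)=c^\sharp|z|^2$, with a constant $c^\sharp\neq0$.
\end{enumerate}
\end{prop}

\section{Solution of the thin-tube limit}\label{sec:limit}

In this section, we solve the system that \eqref{eq:E} becomes at $\varepsilon=0$. With $W=d(gv)\wedge dY$, this system is $\G(\tau,\beta;u)=0$, where
\begin{equation}\label{eq:G}
\begin{aligned}
 \G_1&=\tau^{-1}\partial_sJ=2(\partial Y\cdot\partial v-\bar\partial Y\cdot\bar\partial v),&
 \G_2&=\Pi W+2\partial_s^{-1}\bigl(d(\hat\kappa\cdot Y)\wedge dP\bigr),\\
 \G_3&=[\av{\hat\kappa\cdot\chi}]_\nr,&
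 \G_4&=[\av W]_\rad .
\end{aligned}
\end{equation}
By Proposition~\ref{prop:norms}, $\G$ is a continuous polynomial map from $\R^2\times\mathcal U$ to $\mathcal T$.

\begin{prop}[The limit solution]\label{prop:limit}
There are $\omega$, $\sigma$, $\tau>0$, $\beta<0$ and $u\in\mathcal U$ such that $\G(\tau,\beta;u)=0$, the derivative $D_u\G$ at this point has a bounded right inverse, and the coefficient of $|z|^2$ in $\av{\hat\kappa\cdot\chi}$ is positive.
\end{prop}

The pressure affects $\G_4$ only at first order in $\tau$. We therefore begin by separating the orders $\tau^0$ and $\tau^1$.

\subsection{Parity}

Define involutions of $\mathcal U$ and $\mathcal T$ by
\[
 u^*=\bigl(v(-z,s),-\phi(-z),P_*\bigr),\qquad
 F^*=\bigl(-F_1(-z,s),-F_2(-z,s),F_3(-z),-F_4\bigr).
\]
Replacing $(\tau,u)$ by $(-\tau,u^*)$ replaces $Y(z,s)$ by $-Y(-z,s)$. Hence
\[
 \G(-\tau,\beta;u^*)=\G(\tau,\beta;u)^* .
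\]
Let $\mathcal U_\pm$ and $\mathcal T_\pm$ be the eigenspaces of the involutions. Thus $\mathcal U_+$ contains the even $v$, the odd $\phi$ and all $P_*$, while the whole of $\mathcal S_\rad$ lies in $\mathcal T_-$. For $u_\pm\in\mathcal U_\pm$ we have $(u_++\tau u_-)^*=u_+-\tau u_-$, and so
\begin{equation}\label{eq:F}
 \G(\tau,\beta;u_++\tau u_-)=\F_++\tau\F_- ,
\end{equation}
where $\F_\pm(\tau,\beta;u_+,u_-)\in\mathcal T_\pm$ are polynomial maps that are even in $\tau$.

At $\tau=0$, the two components of $\F=(\F_+,\F_-)$ are the coefficients of $\tau^0$ and $\tau^1$ on the left of \eqref{eq:F}. In the same way, $D\F[\delta u_+,\delta u_-]$ at $\tau=0$ consists of the first two coefficients of $D_u\G[\delta u_++\tau\delta u_-]$. We may therefore compute modulo $\tau^2$. Below, $O(\tau^2)$ means divisibility by $\tau^2$.

\subsection{A current-free approximate solution}

Take $\beta=0$, $\phi=0$, $P_*=0$ and $v=v_2+\tau v_3$, where
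\[
 v_3=\RR\bigl(-\partial_s\det\nabla\chi_2,\,-\Pi(d(gv_2)\wedge d\chi_2)\bigr)+c_3v^\sharp
\]
has degree three and $c_3\in\R$. By \eqref{eq:harmonic},
\begin{align*}
 \G_1&=\tau\bigl(\dv v_3+\partial_s\det\nabla\chi_2\bigr)+O(\tau^2),\\
 W&=\tau\bigl(\curl(gv_3)+d(gv_2)\wedge d\chi_2\bigr)+O(\tau^2).
\end{align*}
The first bracket vanishes. The second is an $s$-independent scalar of degree two, so it is a multiple of $|z|^2$ by \eqref{eq:low}. We choose $c_3$ to cancel it. By \eqref{eq:low} and $\dv\chi_2=0$, we now have
\begin{equation}\label{eq:base}
 J=1+O(\tau^2),\qquad\G_1=O(\tau^2),\qquad W=O(\tau^2),\qquad\av{\hat\kappa\cdot\chi}=U|z|^2 .
\end{equation}
Thus $\F$ vanishes at $\tau=\beta=0$, $u_+=(v_2,0,0)$, $u_-=(v_3,0,0)$. We call this the \emph{base point}.

The vectors $v_2,v_3,v^\sharp$ do not depend on $\sigma$, and they lie in $\A$ for $\sigma=\sigma_1$. From now on we take $\sigma=\sigma_1/2$. Evaluating the weight for $\sigma_1$ at $t=\frac12$ shows that it is at least $2^{-N}e^{\sigma|\nu|}$. Hence these vectors are polynomials in $z,\bar z$ whose coefficient functions lie in $\A$. Multiplication by any of their $z$-derivatives is therefore bounded on $\A^1$.

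\subsection{Response of the current to the pressure}

Let $\Theta$ be a vector of order two, and let $\tau\neq0$. The variation $\delta Y=(\nabla Y)\Theta$ is realised by
\[
 \delta\phi=\av{\delta Y},\qquad\delta v=\tau^{-1}\partial_s\delta Y .
\]
Under this variation,
\begin{equation}\label{eq:Lie}
 \delta J=\dv(J\Theta),\qquad
 \delta W=\dv(W\Theta)+\tau^{-1}\curl\bigl((\nabla Y)^{\mathsf T}g(\nabla Y)\,\partial_s\Theta\bigr).
\end{equation}
The first identity is the Lie derivative of the pulled-back area form. For the second, note that $\tau W$ is the exterior derivative of $g\partial_sY\cdot dY$. Since $g$ does not depend on $z$, the variation of this $1$-form is its Lie derivative along $\Theta$ plus $g\bigl((\nabla Y)\partial_s\Theta\bigr)\cdot dY$.

At the base point,
\[
 (\nabla Y)^{\mathsf T}g\nabla Y=g+\tau g_1+O(\tau^2),\qquad g_1=g\nabla\chi_2+(\nabla\chi_2)^{\mathsf T}g .
\]
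For a radial $Q\in\A^1$ of order four, define
\begin{align*}
 V_0&=\RR(0,\,-2k\times\nabla Q),\\
 V_1&=\RR\bigl(0,\,-\Pi\curl(g_1V_0)-2\partial_s^{-1}(d(\hat\kappa\cdot\chi_2)\wedge dQ)\bigr),\\
 \mathcal DQ&=\bigl[\av{\curl(gV_1+g_1V_0)}\bigr]_\rad .
\end{align*}
The vector $V_0$ is even in $z$ and $V_1$ is odd. The operator $\mathcal D$ preserves the degree.

\begin{lemma}\label{lem:response}
At the base point there is a variation $(\delta u_+,\delta u_-)$, depending linearly and boundedly on $Q$, under which the first two components of $\F_\pm$ are stationary and the fourth component of $\F_-$ varies by $\mathcal DQ$.
\end{lemma}

\begin{proof}
Put $\theta=\partial_s^{-1}(V_0+\tau V_1)$, and take $\delta P_*=Q$ and $\Theta=\tau\theta$. Since $\av\theta=0$, we have $\delta\phi=O(\tau^2)$ and
\[
 \delta v=V_0+\tau\bigl(V_1+(\nabla v_2)\partial_s^{-1}V_0+(\nabla\chi_2)V_0\bigr)+O(\tau^2).
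\]
The two coefficients have the required parities and are bounded in $\A^1$ by a multiple of $\|Q\|_1$. By \eqref{eq:Lie} and \eqref{eq:base}, modulo $\tau^2$,
\[
 \delta\G_1=\dv(V_0+\tau V_1)=0,\qquad
 \delta W=\curl(gV_0)+\tau\curl(gV_1+g_1V_0).
\]
Since $P=0$ at the base point, the variation of the second term of $\G_2$ is, modulo $\tau^2$,
\[
 2k\times\nabla Q+2\tau\,\partial_s^{-1}\bigl(d(\hat\kappa\cdot\chi_2)\wedge dQ\bigr).
\]
By the definitions of $V_0$ and $V_1$, this cancels $\Pi\,\delta W$. Finally, $\curl(gV_0)$ is odd in $z$ and so has no radial part. Hence $\delta\G_4=\tau\mathcal DQ+O(\tau^2)$.
\end{proof}

\begin{prop}[The pressure controls the current]\label{prop:D}
For large $|\omega|$, the operator $\mathcal D$ is an isomorphism from the radial scalars of order four in $\A^1$ onto the radial scalars of order four in $\A$.
\end{prop}

\begin{proof}
The definitions of $V_0$, $V_1$ and $\mathcal D$ contain no derivative in $s$. By Propositions~\ref{prop:norms}, \ref{prop:R} and~\ref{prop:data}(a), the maps $Q\mapsto V_0$ and $Q\mapsto V_1$ are therefore bounded on $\A^1$ uniformly in $\omega$. Since $\av{V_1}=0$,
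\[
 \av{\curl(gV_1)}=\av{\curl((g-\mathrm{Id})V_1)}=O(r)\|Q\|_1 .
\]
In the remaining term we replace $g$, $k$, $\RR$, $\chi_2$ by $\mathrm{Id}$, $k^0=\partial_s^{-1}\kappa$, $\RR_0$, $\chi^0$. Each replacement costs $O(r)$. So $\mathcal D=\mathcal D^0+O(r)$ in operator norm, where
\[
 \mathcal D^0Q=\bigl[\av{\curl(g_1^0V_0^0)}\bigr]_\rad,\qquad
 g_1^0=\nabla\chi^0+(\nabla\chi^0)^{\mathsf T},\qquad V_0^0=\RR_0(0,-2k^0\times\nabla Q).
\]
Proposition~\ref{prop:D0} gives
\[
 \mathcal D^0|z|^{2n}=4(n+1)\frac{|\kappa_{\nu_0}|^2}{\nu_0}\,|z|^{2n}.
\]
Since $\||z|^{2n}\|_1=2n\||z|^{2n}\|$, the operator $\mathcal D^0$ has an inverse of norm at most $|\nu_0|/(2|\kappa_{\nu_0}|^2)$. This bound does not depend on $\omega$ or $\sigma$, and a Neumann series completes the proof.
\end{proof}

We now fix $\omega$ so large that Propositions~\ref{prop:R}, \ref{prop:data} and~\ref{prop:D} hold.

\subsection{The right inverse}

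\begin{proof}[Proof of Proposition~\ref{prop:limit}]
We construct a bounded right inverse of $D\F$ at the base point in three steps. Each step leaves the components treated in the earlier steps unchanged.

\emph{Step 1: the first two components.} Vary only $v$. The first two components of $\delta\F_+$ are $(\dv\delta v_+,\Pi\curl(g\,\delta v_+))$. Those of $\delta\F_-$ are $(\dv\delta v_-,\Pi\curl(g\,\delta v_-))$ plus a bounded linear function of $\delta v_+$. Since $\RR$ raises the degree by one, it respects the parities. Applying it twice, we can give these components any prescribed values.

\emph{Step 2: the current.} The fourth component occurs only in $\F_-$. By Lemma~\ref{lem:response} and Proposition~\ref{prop:D}, we can correct its terms of degree at least four. By Proposition~\ref{prop:data}(c), we can correct its term of degree two by taking $\delta v_-$ to be a multiple of $v^\sharp$. Neither variation changes the first two components.

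\emph{Step 3: the closed-line condition.} Let $\Theta=\Theta_++\tau\Theta_-$ be independent of $s$, with $\Theta_+$ odd and $\Theta_-$ even in $z$. The variation $\delta Y=(\nabla Y)\Theta$ is a relabelling of the field lines. It has $\delta\phi=\Theta$ and $\delta v=(\nabla v)\Theta$, which have the required parities and are bounded in $\A^1$ in terms of $\Theta_\pm$. By \eqref{eq:Lie} and \eqref{eq:base},
\[
 \delta\G_1=\dv(\G_1\Theta)=O(\tau^2),\qquad\delta W=\dv(W\Theta)=O(\tau^2).
\]
As $P=0$, the first, second and fourth components of $\F$ are unchanged. On the other hand,
\[
 \delta\G_3=\bigl[\Theta\cdot\nabla\av{\hat\kappa\cdot\chi}\bigr]_\nr=[2U\,z\cdot\Theta]_\nr .
\]
To change the third component of $\F_\pm$ by $F_\pm\in\mathcal S_\nr$, take $\Theta_\pm=(2U)^{-1}\nabla\mathcal N^{-1}F_\pm$. This is bounded by Proposition~\ref{prop:norms}(e).

The implicit function theorem now gives, for all small $(\tau,\beta)$, a zero $(u_+,u_-)$ of $\F$ near the base point at which $D\F$ has a bounded right inverse. Take $\tau>0$, $\beta<0$ and $u=u_++\tau u_-$. For $\tau\neq0$, the maps $(u_+,u_-)\mapsto u_++\tau u_-$ and $(F_+,F_-)\mapsto F_++\tau F_-$ are isomorphisms. By \eqref{eq:F}, $u$ is thus a zero of $\G$ at which $D_u\G$ has a bounded right inverse. As $(\tau,\beta)\to0$ we have $v\to v_2$, so the coefficient of $|z|^2$ in $\av{\hat\kappa\cdot\chi}$ tends to $U>0$.
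\end{proof}

\section{Construction of the equilibrium and its domain}\label{sec:construction}

In this section, we pass from the limit system to \eqref{eq:E} and then to a solid torus in $\R^3$. The parameters $\omega,\sigma,\tau,\beta$ are fixed as in Proposition~\ref{prop:limit}, and $u_0$ and $P_0$ denote the solution and the pressure profile obtained there.

\subsection{Tubes of positive thickness}

Let $\mathcal L$ be the space of scalars of order two in $\A^1$.

\begin{prop}\label{prop:full}
For all small $\varepsilon>0$, the system $\E=0$ has a solution $(u,\ell)\in\mathcal U\times\mathcal L$, which tends to $(u_0,-P_0)$ as $\varepsilon\to0$.
\end{prop}

\begin{proof}
We first check that $\E$ is an analytic map from a neighbourhood of $(0,u_0,-P_0)$ in $\R\times\mathcal U\times\mathcal L$ to $\mathcal T\times\mathcal L$. The functions $Y$, $\xi$, $\partial_s\xi$ and $\dot\xi=\dot MY+\tau Mv$ lie in $\A^1$. By Proposition~\ref{prop:norms}(a) and~(b), the quotients $(\mu-1)/\varepsilon$ and $(\lambda-1)/\varepsilon$ are analytic with values in $\A^1$, also at $\varepsilon=0$, where
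\begin{equation}\label{eq:mu}
 \frac{\mu-1}\varepsilon\Big|_{\varepsilon=0}=-2\hat\kappa\cdot Y-\tau\ell .
\end{equation}
Next,
\begin{align*}
 \partial_s(\lambda hJ)&=J\,\partial_s(\lambda h)+\tau\lambda h\,\G_1,\\
 d\alpha&=d(\lambda\dot\xi)\wedge d\xi,\\
 \partial_s\alpha&=\partial_s(\lambda\dot\xi)\cdot d\xi+\lambda\dot\xi\cdot d(\partial_s\xi).
\end{align*}
In these formulas and in $d\mu\wedge dP$, each factor carries at most one derivative of an element of $\A^1$. They are therefore analytic with values in $\A$, by Proposition~\ref{prop:norms}(a)--(c). Parts (d) and (e) then give the required regularity of all five components.

It remains to check the orders. On $z=0$ we have $\lambda hJ=1$, $dP=0$ and $\alpha=0$, and also $d\alpha=0$ by \eqref{eq:irrot}. So $\E_1,\E_2,\E_4$ have order one and $\E_5$ has order two.

At $\varepsilon=0$ we have $\lambda=h=1$, and $d\alpha=\tau W$ by \eqref{eq:irrot}. Moreover, $\av{\hat\kappa\cdot Y}=\tau\av{\hat\kappa\cdot\chi}$ because $\av{\hat\kappa}=0$. Using \eqref{eq:mu} and the fact that $P$ is radial, we find
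\begin{gather*}
 \E_5=\ell+P,\qquad\E_1=\G_1,\qquad\E_4=\G_4,\\
 \E_2=\G_2+\tau\,\partial_s^{-1}(d\E_5\wedge dP),\qquad\E_3=\G_3+\tfrac12[\av{\E_5}]_\nr .
\end{gather*}
Thus $\E$ vanishes at $(0,u_0,-P_0)$. Its derivative there has a bounded right inverse: the fifth component prescribes $\delta\ell+\delta P$, and the other four then prescribe $D_u\G[\delta u]$. The implicit function theorem applies.
\end{proof}

\subsection{The embedding}

Fix a small $\varepsilon>0$, and define $X$, $B$ and $p$ by \eqref{eq:X} with $x=\varepsilon\xi$ and $p=\varepsilon\tau P$. By Proposition~\ref{prop:norms}(f), $X$, $\lambda$ and $p$ are real analytic for $|z|<\frac12$.

We have $\xi=Mz+O(|z|^2)$ uniformly in $s$. For small $\rho_0$, the map $z\mapsto\varepsilon\xi(z,s)$ therefore embeds the disc $|z|\le\rho_0$ in the normal plane of $\Gamma$ at $s$, for every $s$, with image inside a fixed tubular neighbourhood of $\Gamma$. Hence $X$ is an analytic embedding of the solid torus $|z|\le\rho_0$. Let $\Omega$ be its image. We shall decrease $\rho_0$ finitely many times, and in particular we may assume that $\lambda>0$ and that $\Omega$ lies in the given neighbourhood of $\Gamma$. By Lemmas~\ref{lem:system} and~\ref{lem:reduction}, $(B,p)$ is a real-analytic solution of \eqref{eq:mhs} on $\Omega$.

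\section{Properties of the equilibrium}\label{sec:properties}

In this section, we prove parts \ref{it:1}--\ref{it:5} of Theorem~\ref{thm:main} and then Corollary~\ref{cor:vacuum}.

\subsection{Pressure surfaces and field lines}

The field $\lambda\partial_sX$ has no zeros, since $X$ is an embedding and $\lambda>0$. The pressure is
\[
 p=\varepsilon\tau\bigl(\beta|z|^2+O(|z|^4)\bigr),\qquad\varepsilon\tau\beta<0,
\]
and it is a function of $|z|^2$. For small $\rho_0$ its derivative with respect to $|z|^2$ is negative on $\Omega$. Its level sets are then $\Gamma$ and the tori $|z|=\rho$, with $0<\rho\le\rho_0$. This proves part~\ref{it:1}.

The field lines are the curves on which $z$ is constant. Since $\varrho$ has order $q$, a line with $z\neq0$ closes after exactly $q$ transits. Along it,
\[
 \xi/z=c+rE\,\bar z/z+O(|z|)
\]
stays in the right half-plane when $\rho_0$ is small, because $r<c$. So the line does not wind relative to the frame $(n_1,n_2)$. That frame makes $\iota$ turns per transit, which proves part~\ref{it:2}.

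\subsection{Net current and magnetic well}

By Lemma~\ref{lem:system}, $\av{dA}$ has no radial part, so its integral over every disc $|z|\le\rho$ vanishes. Lemma~\ref{lem:reduction} gives $I=0$ on every pressure surface, which is part~\ref{it:3}.

The function $\lambda hJ$ is independent of $s$. The flux and the volume inside $|z|=\rho$ are therefore
\[
 \Psi=\varepsilon^2\int_{|z|\le\rho}\lambda hJ,\qquad
 \mathsf V=2\pi\varepsilon^2\int_{|z|\le\rho}\lambda hJ\,\av\mu .
\]
As $\av\mu$ is radial, $d\mathsf V/d\Psi=2\pi\av\mu$. Let $U_0>0$ be the coefficient of $|z|^2$ in $\av{\hat\kappa\cdot\chi}$ for the solution $u_0$. By \eqref{eq:mu} and Proposition~\ref{prop:full}, the coefficient of $|z|^2$ in $\av\mu$ is
\[
 -\varepsilon\tau\bigl(2U_0-\beta+o(1)\bigr)\qquad(\varepsilon\to0).
\]
This is negative for small $\varepsilon$. Since $\Psi=\pi\varepsilon^2\rho^2+O(\rho^4)$ is analytic in $\rho^2$, part~\ref{it:4} holds for small $\rho_0$.

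\subsection{Symmetries}

The force $(\nabla\times B)\times B$ is equivariant under isometries and even in $B$. A symmetry therefore preserves $\nabla p$, its zero set $\Gamma$, and hence $p$. The symmetries form a compact Lie group.

Suppose that this group is infinite. It then contains all rotations about some line, and these preserve $B$. The curve $\Gamma$ is a circle about this line, and the pressure surfaces are tori of revolution. On a meridian of such a torus, the component of $B$ along the meridian has integral $I=0$, so it vanishes at some point. The field line through this point is a circle about the line, which closes after one transit. This contradicts part~\ref{it:2}. Part~\ref{it:5} follows, and the proof of Theorem~\ref{thm:main} is complete.

\subsection{The surrounding vacuum}

\begin{proof}[Proof of Corollary~\ref{cor:vacuum}]
Both $B$ and $\nabla\times B$ are tangent to $\partial\Omega$. Hence $B|_{\partial\Omega}$ is locally the surface gradient of an analytic function $\varphi_0$. By the Cauchy--Kovalevskaya theorem, there is locally a unique analytic harmonic function that equals $\varphi_0$ on $\partial\Omega$ and has zero normal derivative there. Since $\varphi_0$ is unique up to a constant, the gradients of these functions patch together on a thin collar of $\partial\Omega$. They define an analytic field, free of divergence and curl, that agrees with $B$ on $\partial\Omega$. Use this field outside $\Omega$. The resulting $B$ and $p$ are Lipschitz, and they satisfy \eqref{eq:mhs} on both sides of $\partial\Omega$.
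\end{proof}

\appendix

\section{Explicit computations}\label{app}

In this appendix, we compute the harmonic data and the operator $\mathcal D^0$. We use
\[
 M^{-1}V=cV-rE\bar V,\qquad\overline{Mz}=c\bar z+r\bar Ez .
\]

\begin{proof}[Proof of Proposition~\ref{prop:data}]
(a) Expanding \eqref{eq:v2} gives
\[
 v_2=c^2\bigl(b'z\bar z-\tfrac12\bar b'z^2\bigr)+\frac{c^3}{2r}\,b'E\bar z^2
 +cr\bigl(\tfrac12b'\bar Ez^2-\bar b'Ez\bar z\bigr)-\tfrac12r^2\bar b'E^2\bar z^2 .
\]
The first term has frequencies $\pm\nu_0\neq0$, and its primitive is $c^2\chi^0=\chi^0+O(r^2)$. For large $|\omega|$, every other term has a frequency of modulus at least $|\omega|/2$. So $\av{v_2}=0$, and the primitives of these other terms are $O(1/(r|\omega|))$. This is $O(r)$, because $r^2|\omega|=|\gamma|$.

(b) By \eqref{eq:low}, $\av{\hat\kappa\cdot\chi_2}$ is a multiple of $|z|^2$. Up to $O(r)$, its coefficient is the coefficient of $|z|^2$ in $\av{\kappa\cdot\chi^0}$, namely $\Re\av{\bar\kappa b}=|\kappa_{\nu_0}|^2$.

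(c) Consider the octupole datum
\[
 v^{\mathrm o}=\frac1{6c^2r^2}\,M^{-1}\bigl(iE^2(c\bar z+r\bar Ez)^3\bigr).
\]
Before division by $6c^2r^2$, the two terms of $M^{-1}$ each contribute $3ic^2r^2z^2\bar z$ to the mean. Hence $\av{v^{\mathrm o}}=\bar v:=iz^2\bar z$. By \eqref{eq:dbar}, $\dv\bar v=0$ and $\curl\bar v=4|z|^2$. Put
\[
 v^\sharp=v^{\mathrm o}-\bar v+\RR\bigl(0,\Pi\curl(g\bar v)\bigr).
\]
This vector has mean zero. By \eqref{eq:harmonic} and Proposition~\ref{prop:R}, $\dv v^\sharp=0$ and $\Pi\curl(gv^\sharp)=0$. Therefore $\curl(gv^\sharp)=c^\sharp|z|^2$, by \eqref{eq:low}. Since $g\bar v=\bar v+O(r)$ and $\Pi\curl(g\bar v)=O(r)$, we obtain $c^\sharp=-4+O(r)$.
\end{proof}

\begin{prop}[Leading response]\label{prop:D0}
For every $n\geq1$,
\[
 \mathcal D^0|z|^{2n}=4(n+1)\frac{|\kappa_{\nu_0}|^2}{\nu_0}\,|z|^{2n}.
\]
\end{prop}

\begin{proof}
For real $Q$ we have $i\,k^0\times\nabla Q=\overline{k^0}\,\bar\partial Q-k^0\partial Q$. With $Q=|z|^{2n}$ and $z=\rho e^{i\vartheta}$, this gives
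\[
 V_0^0=\partial^{-1}\bigl(k^0\partial Q-\overline{k^0}\,\bar\partial Q\bigr)
 =\rho^{2n}\Bigl(k^0-\frac n{n+1}\,\overline{k^0}\,e^{2i\vartheta}\Bigr).
\]
For any vector $\chi$,
\[
 \bigl(\nabla\chi+(\nabla\chi)^{\mathsf T}\bigr)V=2\Re(\partial\chi)\,V+2(\bar\partial\chi)\,\bar V .
\]
Here $\partial\chi^0=b\bar z-\bar bz$ is imaginary and $\bar\partial\chi^0=bz$, so $g_1^0V=2bz\bar V$. Consequently,
\[
 \oint_{|z|=\rho}(g_1^0V_0^0)\cdot dz=2\rho^2\int_0^{2\pi}\Re(i\bar bV_0^0)\,d\vartheta=4\pi\rho^{2n+2}\Re(i\bar bk^0).
\]
Since $k^0=\sum_\nu\kappa_\nu e^{i\nu s}/(i\nu)$, the mean of $i\bar bk^0$ is $|\kappa_{\nu_0}|^2/\nu_0$. By Stokes' theorem, the mean of the circulation is the integral of $\mathcal D^0|z|^{2n}$ over the disc $|z|\le\rho$. The integral of $|z|^{2n}$ over that disc is $\pi\rho^{2n+2}/(n+1)$, and the formula follows.
\end{proof}

\end{document}
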